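# Beyond the Kim–Sarnak exponent via class field towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Hecke–Maass cusp form satisfies $\lambda(n)\ll n^{7/64-\delta}$ for some $\delta>0$. One can take $\delta=c/\log\log C$, where $C$ bounds the analytic conductor. The same saving holds at the archimedean place, over every number field, and in the best known bounds towards the Ramanujan conjecture for $\mathrm{GL}_m$. The proof uses solvable base change along a Golod–Shafarevich tower.

## 1. Introduction

Let $F$ be a number field and $\pi$ a unitary cuspidal automorphic representation of $\mathrm{GL}_m(\mathbb A_F)$. The Langlands parameter of $\pi_v$ has the form $\bigoplus_j\phi_j\otimes|\cdot|_v^{\sigma_j}$, with $\phi_j$ tempered and $\sigma_j$ real. Put $\theta(\pi_v)=\max_j|\sigma_j|$. We call $\pi_v$ *spherical* if its parameter is a sum of characters $|\cdot|_v^s$.

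The Ramanujan conjecture asserts that $\theta(\pi_v)=0$. For a Maass form this says that $|\lambda(p)|\le 2$ and that the Laplace eigenvalue is at least $1/4$.

For a general Maass form the conjecture is known at many primes. Following Ramakrishnan [Ra] and Kim–Shahidi [KSh2], Luo and Zhou [LZ] showed that these primes have lower natural density at least $34/35$, and they bounded the least one. See also [HZ].

The best general bounds valid at every place are $\theta(\pi_v)\le\theta_m$, where
$$\theta_2=\frac7{64},\qquad\theta_3=\frac5{14},\qquad\theta_4=\frac9{22},\qquad\theta_m=\frac12-\frac1{m^2+1}\quad(m\ge5).$$
For $m\le4$ these are due to Kim and Sarnak [Ki2, Appendix 2] over $\mathbb Q$, and to Blomer and Brumley [BB] over number fields. For $m\ge5$ they are due to Luo, Rudnick and Sarnak [LRS], and to Müller and Speh [MS] at ramified places. The exponent $7/64$ dates from 2003 and is still quoted as the record in 2026 [AH, BP]. To my knowledge, no smaller exponent was known for even one Maass cusp form on $\mathrm{SL}_2(\mathbb Z)$.

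**Theorem 1.** *Let $F$ be a number field and $m\ge2$. There is $c=c(F,m)>0$ with the following property. If $\pi$ is a unitary cuspidal automorphic representation of $\mathrm{GL}_m(\mathbb A_F)$ of analytic conductor at most $C$, where $C\ge16$, then*
$$\theta(\pi_v)\le\theta_m-\frac{c}{\log\log C}.$$
*This holds at every place $v$ if $m=2$ or $m\ge5$, and at every place where $\pi_v$ is spherical if $m=3,4$.*

The saving does not depend on $v$, so it is a power saving for the Hecke eigenvalues.

**Corollary 2.** *There is an absolute constant $c>0$ such that the following hold.*

1. *A primitive Hecke–Maass cusp form of level $N$, any nebentypus, and eigenvalue $1/4+t_\phi^2$ satisfies*
$$|\lambda(n)|\le d(n)\,n^{7/64-\delta}\quad(n\ge1),\qquad\delta=\frac c{\log\log\big(16+N(1+|t_\phi|)\big)}.$$
2. *Every congruence subgroup $\Gamma\subset\mathrm{SL}_2(\mathbb Z)$ of level $N$ satisfies*
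$$\lambda_1(\Gamma\backslash\mathbb H)\ge\frac{975}{4096}+\frac c{\log\log(16+N)}.$$

Both parts follow from the case $F=\mathbb Q$, $m=2$. For the second, note that an exceptional eigenvalue equals $\frac14-\theta(\pi_\infty)^2$ for a cuspidal $\pi$ of analytic conductor $O(N^2)$.

The constant $c$ is small, and the saving decays slowly with the conductor. I do not obtain a single exponent below $7/64$ that is valid for all forms at once.

### The idea

The method of Duke and Iwaniec [DI] isolates one coefficient of an $L$-function of degree $d$ by a congruence, and then applies the functional equation. The dual sum contains hyper-Kloosterman sums. Deligne's bound for them leads to the exponent $(d-1)/(d+1)$.

Suppose that $N\mathfrak p\equiv1\pmod d$. Then the hyper-Kloosterman sum modulo $\mathfrak p^2$ vanishes unless its argument is a $d$-th power. Its mean absolute value is therefore at most $d^{-1/2}$ times its root mean square. So each such factor of the modulus gains a constant.

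In a fixed field, an ideal has too few prime factors for this to change an exponent. We instead base change to fields of degree $n\to\infty$ in which $t$ fixed rational primes have residue degree at most $2$. A modulus of norm $\exp(O(nt\log t))$ then gains a factor $\exp(nt/5)$. The discriminant and conductor cost only $\exp(O(n\sqrt t\log t))$.

The idea of multiplying a local gain along a class field tower comes from OpenAI's disproof of the unit distance conjecture; see [A+] and Sawin's refinement [Sa]. The towers are built by cutting by Frobenius elements, as in [HMR]. As in [BB], we handle units by using Hecke characters of infinite order. As in [LRS], we treat all places alike by using the zeros of a partial $L$-function that are forced by a local pole.

## 2. A general statement

A *unitary isobaric* representation is an isobaric sum of unitary cuspidal ones. We write $A_v(\cdot)$ for Satake parameters.

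**Theorem 3.** *Let $\Pi$ be unitary isobaric on $\mathrm{GL}_m(\mathbb A_F)$, with $m\ge2$. Let $R$ be one of the representations $\mathrm{std}\otimes\mathrm{std}^\vee$ and $\mathrm{Sym}^2$ of $\mathrm{GL}_m(\mathbb C)$, and put $d=\dim R\ge3$. Suppose that $\tau_1,\dots,\tau_k$ are unitary isobaric representations over $F$ such that*
$$\big|\operatorname{tr}R(A_v(\Pi)^j)\big|\le\sum_{i=1}^k\big|\operatorname{tr}A_v(\tau_i)^j\big|^2\qquad(j\ge1)\tag{1}$$
*at every finite place where $\Pi$ and all the $\tau_i$ are unramified. Let $C\ge16$ bound the analytic conductors of $\Pi$ and the $\tau_i$. Let $v_0$ be a place of $F$, with $\Pi_{v_0}$ spherical if $R=\mathrm{Sym}^2$. Then*
$$2\theta(\Pi_{v_0})\le\frac{d-1}{d+1}-\frac c{\log\log C},$$
*where $c>0$ depends only on $F$, $m$, $k$ and the ranks of the $\tau_i$.*

**Deduction of Theorem 1.** For $m\ge5$, take $\Pi=\tau_1=\pi$ and $R=\mathrm{std}\otimes\mathrm{std}^\vee$.

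For $m\le4$ we take $R=\mathrm{Sym}^2$. We use the theorem that $\wedge^2$ on $\mathrm{GL}_4$ and $\mathrm{Sym}^4$ on $\mathrm{GL}_2$ send unitary cuspidal representations to unitary isobaric ones, compatibly with the local parameters at all places [Ki2, He]. In particular, these lifts have conductor $C^{O(1)}$.

For $m=3,4$, take $\Pi=\pi$, so that $d=6$ or $10$. The identity $\operatorname{tr}\mathrm{Sym}^2A=(\operatorname{tr}A)^2-\operatorname{tr}\wedge^2A$ gives (1) with $\{\tau_i\}=\{\pi,\mathbf 1,\wedge^2\pi\}$. For $m=3$, $\wedge^2\pi$ is a twist of $\tilde\pi$.

For $m=2$, take $\Pi=\mathrm{Sym}^4\pi\otimes\omega_\pi^{-2}$, so that $d=15$. A nontempered $\pi_v$ has parameter $\mu|\cdot|^\theta\oplus\mu|\cdot|^{-\theta}$ with $\mu$ unitary. Then $\Pi_v$ has parameter $\bigoplus_{j=-2}^2|\cdot|^{2j\theta}$, so it is spherical and $\theta(\Pi_v)=4\theta$.

At a finite nontempered place the eigenvalues of $A_v(\Pi)$ are positive, so the left side of (1) is at most $(\operatorname{tr}A_v(\Pi)^j)^2$. At a tempered place it is at most $15$. Thus (1) holds with $\Pi$ and fifteen copies of $\mathbf 1$. Theorem 3 gives $8\theta(\pi_v)\le7/8-c/\log\log C$. ∎

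The rest of the paper proves Theorem 3. The letter $A$ denotes a positive constant that may change from line to line. Unless we say otherwise, $A$ and all implied constants depend only on $F$, $m$, $k$ and the ranks of the $\tau_i$.

Put $\beta=2\theta(\Pi_{v_0})$. Since $(d-1)/(d+1)\ge1/2$, we may assume that $\beta>2/5$.

## 3. Automorphic input

Let $K/F$ be Galois of $2$-power degree. For a place $w$ of $K$, let $|\cdot|_w$ be the normalized absolute value and $U_w=\{x:|x|_w=1\}$. For finite $w$, let $q_w$ be the residue cardinality and $\varpi$ a uniformizer.

For a local or global quasi-character $\xi$, define $\operatorname{Re}\xi$ by $|\xi|=|\cdot|^{\operatorname{Re}\xi}$. We call $\xi_w$ unramified if it is trivial on $U_w$, including when $w\mid\infty$. We use the standard additive character $\psi=\psi_{\mathbb Q}\circ\operatorname{Tr}$.

**(F1) Base change** [AC; HT, Lemma VII.2.6]. There are unitary isobaric representations $\Pi_K$ and $\tau_{i,K}$ over $K$ whose local parameters are the restrictions of those of $\Pi$ and $\tau_i$. Restriction preserves $\theta$ and sphericity.

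In this section $\rho=(\rho_w)$ denotes the system of local parameters of $R(\Pi_K)$, or of one of the $\tau_{i,K}\times\tilde\tau_{i,K}$.

**(F2) An initial bound** [LRS, MS]. There is $\alpha\in(0,1/10]$, depending only on the ranks, such that $2\theta\le1-4\alpha$ for all local components of $\Pi$ and the $\tau_i$. In particular $\beta\le1-4\alpha$. Also, the local factor
$$\gamma(\xi_w,\rho_w)=\varepsilon(0,\rho_w\otimes\xi_w,\psi_w)\,\frac{L(1,\rho_w^\vee\otimes\xi_w^{-1})}{L(0,\rho_w\otimes\xi_w)}$$
is holomorphic for $\operatorname{Re}\xi_w<4\alpha$.

**(F3) Functional equation.** Let $\xi$ be a Hecke quasi-character. Let $S$ be a finite set containing the archimedean places and all places where $K/\mathbb Q$, the representations or $\xi$ ramify. Put $L^S(\xi,\rho)=\prod_{w\notin S}L(0,\rho_w\otimes\xi_w)$. Then $s\mapsto L^S(\xi|\cdot|^s,\rho)$ continues to a meromorphic function of finite order [GL], and
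$$L^S(\xi,\rho)=\prod_{w\in S}\gamma(\xi_w,\rho_w)\cdot L^S(|\cdot|\xi^{-1},\rho^\vee).\tag2$$
This is Shahidi's functional equation [Sh2]. Twisted symmetric squares arise from the Siegel parabolic of an odd GSpin group. Shahidi's factors agree with those above by [Sh2, HT, CST, She]. At each finite place we will only need the case where the character or the automorphic representation is unramified.

**(F4) Convexity over $F$.** For $0<\eta\le1$, the Euler product of $L(1+\eta,\tau_i\times\tilde\tau_i)$ over any set of unramified finite places of $F$ is at most $(C/\eta)^A$. Indeed, the logarithms of these Euler factors have nonnegative coefficients. Cauchy–Schwarz reduces the claim to cuspidal $\tau_i$, where it is the standard convexity bound.

The next lemma uses Kim and Shahidi's device of removing poles by a ramified twist [KSh1].

**Lemma 4.** *Let $\chi$ be a unitary Hecke character of $K$, ramified at some finite place where $\Pi_K$ and the $\tau_{i,K}$ are unramified. Let $S$ be as in (F3). Then $L^S(\chi|\cdot|^s,\rho)$ is entire and has polynomial growth in vertical strips.*

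*Suppose also that $w_0\in S$ and that $\chi_{w_0}$ is unramified. In the symmetric square case suppose that $\Pi_{K,w_0}$ is spherical. Then $L(s,\rho_{w_0}\otimes\chi_{w_0})\,L^S(\chi|\cdot|^s,\rho)$ is entire.*

*Proof.* Factor the $L$-function according to the cuspidal constituents. The hypothesis on $\chi$ excludes poles of the completed Rankin–Selberg factors [MW1, Appendice], and reciprocals of local $L$-factors are entire. It remains to treat $\mathrm{Sym}^2\sigma\otimes\chi$ for a cuspidal constituent $\sigma$ on $\mathrm{GL}_r$. For $r=1$ this is Hecke's theorem, so let $r\ge2$.

Let $T=S$ or $T=S\setminus\{w_0\}$, and let $L^\flat(s)$ be the product of the local factors at all places outside $T$. Consider the global intertwining operator $M(s)$ attached to $(\sigma,\chi)$ and the Siegel parabolic of $\mathrm{GSpin}_{2r+1}$. It can have a pole in $\operatorname{Re}s>0$ only if some unitary unramified twist of the inducing datum is Weyl invariant [MW2, IV.3.12; Ki1, Proposition 2.1]. That would give $\tilde\sigma\cong\sigma\otimes\chi|\cdot|^{iy}$ for some real $y$, which the hypothesis excludes.

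By the Gindikin–Karpelevich formula, with $s$ suitably normalized, $M(s)$ acts on vectors that are spherical outside $T$ as
$$\frac{L^\flat(s)}{L^\flat(s+1)}\bigotimes_{w\in T}M_w(s).$$
The local operators $M_w(s)$ do not vanish identically at any $s$ [Sh1]. Hence the quotient is holomorphic for $\operatorname{Re}s>0$. Starting from large $\operatorname{Re}s$ and moving left in steps of one, we see that $L^\flat(s)$ is holomorphic for $\operatorname{Re}s>0$.

The same holds for the dual $L$-function. So (2) and (F2) show that $L^\flat(s)$ is also holomorphic for $\operatorname{Re}s<4\alpha$. Polynomial growth of $L^S$ follows from (F3) and the Phragmén–Lindelöf principle. ∎

## 4. The fields

Let $t_0$ be a large constant, and put
$$t=\lceil t_0+(\log C)^2\rceil,\qquad B=\exp(\sqrt t\log t),\qquad\eta=1/t.$$
Then $C\le B$ and $t\le B$. If $v_0$ is finite, let $p$ be its residue characteristic. If $v_0$ is archimedean, ignore all conditions on $p$ below.

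Choose distinct primes $r_1,\dots,r_t\in(t,t^2]$ that split completely in $F(\zeta_d)$, differ from $p$, and do not lie below a ramified place of $\Pi$ or any $\tau_i$. Only $O(\log C)$ primes are excluded. So this is possible by the Chebotarev theorem for a fixed field.

**Lemma 5.** *There are Galois extensions $E/\mathbb Q$ of arbitrarily large $2$-power degree, tamely ramified and of root discriminant at most $B^4$, in which $r_1,\dots,r_t,p$ are unramified of residue degree at most $2$.*

*Proof.* Put $g=\lceil3\sqrt t\rceil$. Choose distinct primes $\ell_1,\dots,\ell_g\le t$, congruent to $1$ modulo $4$ and different from $p$. Consider the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside the $\ell_i$. It has generator rank $g$ and relation rank at most $g$ [Ko, Theorems 11.5 and 11.8].

Take its quotient by the squares of the Frobenius elements at $r_1,\dots,r_t,p$. Squares lie in the Frattini subgroup. So the quotient has generator rank $g$ and relation rank at most $g+t+1<g^2/4$. By the Golod–Shafarevich theorem it is infinite.

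Its finite quotients give the fields $E$. The ramification is tame because the $\ell_i$ are odd. Hence the root discriminant is at most $\prod_i\ell_i\le t^g\le B^4$. ∎

Put $K=FE$ and $n=[K:\mathbb Q]$. Then $|D_K|\le B^{An}$. **From now on $n$ is sufficiently large in terms of all the other data, including $v_0$ and $t$.** We write
$$U\lesssim V\quad\text{to mean}\quad U\le B^{An}V.$$

Fix a place $w_0\mid v_0$ of $K$. If $v_0$ is finite, then $K_{w_0}/F_{v_0}$ is unramified of degree at most $2$. So in all cases there are at most two possibilities for $K_{w_0}$. A constant depending only on the local data at $w_0$ is therefore at most $2^n$, and hence is $\lesssim1$. This is why the final saving does not depend on $v_0$.

Let $P$ be the set of primes of $K$ above $r_1,\dots,r_t$, and put
$$\mathfrak s=\prod_{\mathfrak p\in P}\mathfrak p^2,\qquad H=N\mathfrak s=\prod_ir_i^{2n}.$$
Every $\mathfrak p\in P$ is unramified over $\mathbb Q$ and satisfies $N\mathfrak p\equiv1\pmod d$. With $\varphi$ denoting Euler's function,
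$$|P|\ge tn/2,\qquad t^{2tn}\le H\le t^{4tn},\qquad\varphi(\mathfrak s)\ge4^{-n}H.\tag3$$

Let $S$ consist of $P$, the place $w_0$, the archimedean places, the places dividing the different $\mathfrak d$ of $K$, and the places above ramified places of $\Pi$ or the $\tau_i$.

For $w\mid\infty$ put $\kappa_w=C$. For finite $w\in S$, let $\kappa_w$ be the product of $q_w$, $N\mathfrak d_w$, and the norms of the local conductors of $\Pi_K$ and the $\tau_{i,K}$. Thus $\kappa_w=q_w$ for $w\in P$. A tame extension of ramification index $e$ multiplies conductor exponents by at most $e$. Therefore
$$\prod_{w\in S\setminus P}\kappa_w\lesssim1,\qquad\prod_{w\in P}\kappa_w\le H.\tag4$$

Let $w\in S$ and $-2\le\operatorname{Re}\xi_w\le3\alpha$. Suppose that $\xi_w$ is unramified if $w\notin P$, and has conductor exponent at most $2$ if $w\in P$. Then for each $\rho$ of Section 3,
$$|\gamma(\xi_w,\rho_w)|\le\begin{cases}\kappa_w^A,&w\text{ finite},\\ \kappa_w^A(1+|\operatorname{Im}s|)^A,&w\mid\infty,\ \xi_w=|\cdot|^s.\end{cases}\tag5$$
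Indeed, by (F2) we stay at distance at least $\alpha$ from all poles. The bound then follows from the definition of the local factors, the conductor bound for pairs [BH], and Stirling's formula.

We also need many auxiliary primes whose norms are only exponential in $n$.

**Lemma 6.** *For every $z\ge|D_K|$ there is $Q\in[z,z^A]$ such that $K$ has $\gg Q/\log Q$ prime ideals with norm in $(Q,2Q]$.*

*Proof.* Put $\mathcal L=\log|D_K|$. By Minkowski's bound, $\mathcal L\gg n$.

By Stark [St, Lemma 3 and Theorem 3], a zero $\varrho$ of $\zeta_K$ with $|1-\varrho|<1/(4\mathcal L)$ is real and simple. It is then a zero of $\zeta_{F'}$ for some $F\subset F'\subset K$ with $[F':F]\le2$. The fields $F'$ have bounded discriminant, so they lie in a finite set independent of $n$. Hence no such zero exists when $n$ is large.

Put $J(u)=-\zeta_K'/\zeta_K(1+u)=\sum_{\mathfrak a}\Lambda(\mathfrak a)N\mathfrak a^{-1-u}$. For $0<u\le1$, the Hadamard factorization gives
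$$J(u)=\frac1u-\sum_\varrho\operatorname{Re}\frac1{1+u-\varrho}+O(\mathcal L).$$
Since $J\ge0$, the sum over zeros is $O(\mathcal L)$ at $u=1/\mathcal L$. For smaller $u$, each term is at most $25$ times its value at $1/\mathcal L$, because $|1-\varrho|\ge1/(4\mathcal L)$. Thus $J(u)=1/u+O(\mathcal L)$ for $0<u\le1/\mathcal L$.

Take $u=1/(h\log z)$, where $h$ is a large absolute constant. We discard three sets of terms of $J(u)$.

- Those with $N\mathfrak a\le z$ contribute at most $eJ(1/\log z)$.
- Those with $N\mathfrak a>z^{h^2}$ contribute at most $e^{-h/2}J(u/2)$.
- The higher prime powers contribute $O(n)$.

Each contribution is $O(\log z)$, uniformly in $h$. So for $h$ large,
$$\sum_{z<N\mathfrak q\le z^{h^2}}\frac{\log N\mathfrak q}{N\mathfrak q}\ge\log z.$$
One of the $O(\log z)$ dyadic ranges therefore contributes $\gg1$. ∎

## 5. An upper bound uniform in the degree

### Mellin inversion

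At a finite place, normalize $d^\times x$ by $\operatorname{vol}U_w=1$. At an archimedean place, use the probability measure on $U_w$ times $d|x|_w/|x|_w$. Locally and globally, write $\hat f(\xi)=\int f(x)\xi(x)\,d^\times x$, and let $d\xi$ be the dual measure.

Fourier inversion on $K^\times\backslash\mathbb A_K^\times$ gives
$$\sum_{x\in K^\times}\Phi(xz)=\int_{\operatorname{Re}\xi=\sigma}\hat\Phi(\xi)\,\xi(z)^{-1}d\xi,\tag6$$
where $\xi$ runs over Hecke quasi-characters. This holds when $\Phi$ is continuous, $\Phi|\cdot|^\sigma$ is integrable, the sum converges locally uniformly, and the integral converges absolutely.

The Hecke quasi-characters form a countable union of complex lines $\{\chi|\cdot|^s\}$. We shift contours on each line separately, so the growth bound in Lemma 4 need not be uniform.

**Lemma 7.** *Let $\omega$ be a character of $\prod_wU_w$ that is trivial at the archimedean places. For a unitary Hecke character $\chi$ extending $\omega$, write $\chi_w=|\cdot|_w^{iy_w}$ for $w\mid\infty$. Then*
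$$\int_{\chi\text{ extending }\omega}\ \prod_{w\mid\infty}(1+|y_w|)^{-2}\,d\chi\le A^n.$$

*Proof.* Fix integers $j_w$ for $w\mid\infty$. Put $\Phi_w=\omega_w^{-1}\mathbf 1_{U_w}$ at finite places, and
$$\Phi_w(x)=\max\big(0,\,1-\big|\log|x|_w\big|\big)\,|x|_w^{-ij_w}$$
at archimedean places. On unitary characters $\hat\Phi$ is nonnegative. It is thus integrable, being the nonnegative Fourier transform of a continuous compactly supported function on the idele class group. Moreover $\hat\Phi(\chi)\ge2^{-n}$ if $\chi$ extends $\omega$ and $|y_w-j_w|\le1$ for all $w\mid\infty$.

By (6), the measure of this set of $\chi$ is at most $2^n$ times the number of $x\in\mathcal O_K$ with $|x|_w\le e$ for all $w\mid\infty$. Distinct algebraic integers differ by at least $1$ in some embedding, so a packing argument bounds this number by $A^n$. Now sum over $(j_w)$. ∎

### The majorant

From now on $\rho$ denotes the system of parameters of $R(\Pi_K)$. Define coefficients on integral ideals prime to $S$ by
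$$L^S(\xi,\rho)=\sum_{\mathfrak a}a(\mathfrak a)\xi(\mathfrak a),\qquad\mathcal D(\xi):=\prod_iL^S(\xi,\tau_{i,K}\times\tilde\tau_{i,K})=\sum_{\mathfrak a}b(\mathfrak a)\xi(\mathfrak a).$$
Extend $a$ and $b$ by zero to nonintegral ideals. By unitarity, the coefficients attached to $\rho^\vee$ are $\overline{a(\mathfrak a)}$.

Base change raises Satake parameters to powers, so (1) persists over $K$. Comparing logarithms of Euler factors and exponentiating gives $|a(\mathfrak a)|\le b(\mathfrak a)$.

At a real point, the logarithm of the product of the factors of $\mathcal D$ above $v$ is at most $[K:F]$ times the corresponding logarithm over $F$. This again uses nonnegativity of the coefficients. So (F4) gives
$$|\mathcal D(\xi)|\le(Ct)^{An}\lesssim1\qquad(\operatorname{Re}\xi\ge1+\eta).\tag7$$

For $w\in S$, partition $K_w^\times$ into *cells*:

- for $w=\mathfrak p\in P$, the cosets of $1+\mathfrak p^2$;
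- for other finite $w$, the cosets of $U_w$;
- for $w\mid\infty$, the sets $e^j\le|x|_w<e^{j+1}$ with $j\in\mathbb Z$.

For a function $g$ on $K_w^\times$ put
$$\|g\|_\sigma=\sum_{\text{cells }\mathcal C}\operatorname{vol}(\mathcal C)\,\sup_{x\in\mathcal C}|g(x)|\,|x|_w^\sigma.$$

For finite $w\in S$, let $e_w$ be the indicator of the cell containing $1$. For $w\mid\infty$, let $e_w(x)=h(\log|x|_w)$. Here $h:\mathbb R\to[0,1]$ is a fixed smooth function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Write $(x)^S$ for the prime-to-$S$ part of the ideal of $x$.

**Proposition 8.** *Let $g=\bigotimes_{w\in S}g_w$, and let $\mathfrak a$ be a fractional ideal prime to $S$. Then*
$$\sum_{x\in K^\times}b\big((x)^S\mathfrak a\big)|g(x)|\lesssim N\mathfrak a^{1+\eta}\prod_{w\in S}\|g_w\|_{1+\eta}+H^AN\mathfrak a^{1-\alpha}\prod_{w\in S}\|g_w\|_{1-\alpha}.$$

The essential feature is that the first term loses no factor of the form $A^{|P|}$.

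*Proof.* Consider a product of cells. It has volume $1/\varphi(\mathfrak s)$. Choose a point $y$ in it and put $Y=N\mathfrak a\prod_{w\in S}|y_w|_w$. It suffices to show that the sum of $b((x)^S\mathfrak a)$ over $x$ in this product is
$$\lesssim Y^{1+\eta}/\varphi(\mathfrak s)+H^AY^{1-\alpha}.\tag8$$
By the product formula the sum vanishes unless $Y\ge e^{-n}$, so assume this.

Put $\Phi(z)=b((z)^S)\prod_{w\in S}e_w(z_w)$. Choose an idele $z$ with $z_w=y_w^{-1}$ for $w\in S$ and $(z)^S=\mathfrak a$. Then $|z|=1/Y$. Our sum is at most
$$\sum_x\Phi(xz)=\frac1{\varphi(\mathfrak s)}\int_{\operatorname{Re}\xi=1+\eta}\mathcal D(\xi)\prod_{w\mid\infty}\hat e_w(\xi_w)\ \xi(z)^{-1}d\xi.$$
Here $\xi$ has conductor dividing $\mathfrak s$ and is unramified at infinity. There are at most $\varphi(\mathfrak s)$ possibilities for its restriction to $\prod_wU_w$. Each archimedean $\hat e_w$ decays rapidly in vertical strips.

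By (7) and Lemma 7, the everywhere unramified $\xi$ contribute $\lesssim Y^{1+\eta}/\varphi(\mathfrak s)$.

Every other $\xi$ is ramified at a place of $P$. Lemma 4 lets us shift its contour to $\operatorname{Re}\xi=-1$. There (2), (4), (5) and (7) give
$$|\mathcal D(\xi)|\lesssim H^A\prod_{w\mid\infty}(1+|\operatorname{Im}s_w|)^A,\qquad\text{where }\xi_w=|\cdot|^{s_w}.$$
By Lemma 7 these $\xi$ contribute $\lesssim H^AY^{-1}$ in total. Since $Y\ge e^{-n}$, this is $\lesssim H^AY^{1-\alpha}$, which proves (8). ∎

## 6. Local test functions

We choose a function $f_w$ with $f_w(1)=1$ at each $w\in S$, and also at an auxiliary prime $\mathfrak q\notin S$. Its dual is
$$f_w^*(x)=|x|_w^{-1}\int_{\operatorname{Re}\xi=\sigma}\gamma(\xi,\rho_w)\hat f_w(\xi)\,\xi(x)\,d\xi,\qquad-2\le\sigma\le3\alpha.\tag9$$
In each case $\hat f_w$, continued analytically if necessary, is holomorphic in this strip. So (9) does not depend on $\sigma$, and
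$$\widehat{f_w^*}(|\cdot|\xi^{-1})=\gamma(\xi,\rho_w)\hat f_w(\xi)\qquad(-2<\operatorname{Re}\xi<3\alpha).\tag{10}$$

### The places $w\in S\setminus\{w_0\}$

Take $f_w=e_w$. Using (5) on the two edges of the strip gives
$$|f_w^*(x)|\le\kappa_w^A\min\big(|x|_w^{3\alpha-1},|x|_w^{-3}\big).\tag{11}$$
Hence, for $\sigma\in\{1-\alpha,1+\eta\}$,
$$\|f_w\|_\sigma\le A,\qquad\|f_w^*\|_\sigma\le\kappa_w^A.\tag{12}$$
For $\mathfrak p\in P$ we have exactly $\|f_{\mathfrak p}\|_\sigma=1/\varphi(\mathfrak p^2)$.

We will use the following formula at the primes in $P$ and at $\mathfrak q$, where $\rho_w$ and $\psi_w$ are unramified. If $\xi$ has conductor exponent $j\ge1$ and restricts to $\omega$ on $U_w$, then
$$\gamma(\xi,\rho_w)=\lambda^j\,\xi(\varpi)^{jd}\,\mathfrak g(\omega)^d,\qquad\mathfrak g(\omega)=\sum_{u\in(\mathcal O_w/\varpi^j)^\times}\omega(u)^{-1}\psi_w(u/\varpi^j).\tag{13}$$
Here $\lambda$ is the product of the Satake eigenvalues of $\rho_w$, so $|\lambda|=1$. Also $|\mathfrak g(\omega)|=q_w^{j/2}$.

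The next lemma is the source of the saving.

**Lemma 9.** *Let $\mathfrak p\in P$ and $r=N\mathfrak p$. Then $\|f_{\mathfrak p}^*\|_{1+\eta}\le\frac23\,r^{d-1+2d\eta}$.*

*Proof.* We have $\hat f_{\mathfrak p}(\xi)=1/(r(r-1))$ if $\xi$ has conductor exponent at most $2$, and $\hat f_{\mathfrak p}(\xi)=0$ otherwise. Write $f_{\mathfrak p}^*=g_0+g_1+g_2$ according to the conductor exponent in (9). These functions are constant on cells, so $\|g_j\|_\sigma=\int|g_j(x)||x|^\sigma d^\times x$.

For $j=1,2$, formula (13) shows that $g_j$ is supported on the set of $x=\varpi^{-jd}z$ with $z\in U_{\mathfrak p}$. There
$$|x|\,g_j(x)=\lambda^jW_j(z),\qquad W_j(z)=\frac1{r(r-1)}\sum_{\omega\text{ of conductor }\mathfrak p^j}\mathfrak g(\omega)^d\omega(z).$$
There are $r-2$ characters of conductor $\mathfrak p$ and $(r-1)^2$ of conductor $\mathfrak p^2$. By Parseval's identity, the $L^2(U_{\mathfrak p})$ norm of $W_1$ is at most $r^{(d-3)/2}$, and that of $W_2$ equals $r^{d-1}$. In particular,
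$$\|g_1\|_{1+\eta}\le r^{(d-3)/2+d\eta}.$$

Now let $\omega$ have conductor $\mathfrak p^2$. There is a unit $c_\omega$ such that $\omega(1+\varpi y)=\psi_{\mathfrak p}(c_\omega y/\varpi)$ for all integral $y$. Replace $u$ by $u(1+\varpi y)$ in $\mathfrak g(\omega)$ and average over $y$. Only the terms with $u\equiv c_\omega\pmod{\mathfrak p}$ survive.

Since $d\mid r-1$, there is a character $\mu$ modulo $\mathfrak p$ of exact order $d$. The characters $\omega$ and $\omega\mu$ agree on $1+\mathfrak p$. It follows that
$$\mathfrak g(\omega\mu)=\mu(c_\omega)^{-1}\mathfrak g(\omega),\qquad\text{so}\qquad\mathfrak g(\omega\mu)^d=\mathfrak g(\omega)^d.$$
Hence $W_2=\mu W_2$. So $W_2$ is supported on $\ker\mu$, which has measure $1/d$. By Cauchy–Schwarz,
$$\|g_2\|_{1+\eta}\le d^{-1/2}r^{d-1+2d\eta}.$$

Finally, let $\nu_1,\dots,\nu_d$ be the Satake eigenvalues of $\rho_{\mathfrak p}$. They satisfy $|\nu_i|^{\pm1}\le r^{1-4\alpha}$, and
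$$\gamma(|\cdot|^s,\rho_{\mathfrak p})=\prod_i\frac{1-\nu_ir^{-s}}{1-\nu_i^{-1}r^{s-1}}.$$
Expand this in powers of $r^s$ on the line $\operatorname{Re}s=-\eta$. We obtain
$$\|g_0\|_{1+\eta}\le\frac1{r(r-1)}\prod_i\frac{1+|\nu_i|r^\eta}{1-|\nu_i|^{-1}r^{-1-\eta}}\ll r^{d-2+d\eta}.$$
The sum of the three bounds is at most $(d^{-1/2}+O(1/r))\,r^{d-1+2d\eta}$. Since $d\ge3$ and $r>t\ge t_0$, the lemma follows. ∎

### The place $w_0$

The factor $L(s,\rho_{w_0})$ has a pole at a point $s_0$ with $\operatorname{Re}s_0=\beta$. In the symmetric square case this follows from sphericity. In the tensor product case, unitarity gives summands $\phi\otimes|\cdot|^{\beta/2}$ and $\phi\otimes|\cdot|^{-\beta/2}$ in the parameter of $\Pi_{K,w_0}$, with $\phi$ tempered. So $\rho_{w_0}$ has the summand $|\cdot|^{-\beta}$.

For a parameter $X\ge1$, put
$$f_{w_0}(x)=|x|_{w_0}^{-s_0}\,V(|x|_{w_0}/X).$$
If $w_0$ is finite, $V$ is the indicator of $(0,1]$ and $X$ is a power of $q_{w_0}$. If $w_0$ is archimedean, $V$ is a fixed smooth function equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Then
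$$\hat f_{w_0}(|\cdot|^s)=X^{s-s_0}\hat V(s-s_0).$$
In the finite case $\hat V(s)=(1-q_{w_0}^{-s})^{-1}$. In the archimedean case $\hat V$ decays rapidly in vertical strips, and its only pole is a simple one at $0$. In both cases,
$$\hat f_{w_0}(|\cdot|^s)\big/L(s,\rho_{w_0})\quad\text{is entire.}\tag{14}$$

Since $\beta>2/5>3\alpha$, the poles of $\hat f_{w_0}$ lie to the right of the strip in (9). The two edges of that strip give
$$|f_{w_0}^*(x)|\lesssim X^{1-\beta}\min\big((X|x|)^{3\alpha-1},(X|x|)^{-3}\big).\tag{15}$$
Since $\beta\le1-4\alpha$, we get for $\sigma\in\{1-\alpha,1+\eta\}$
$$\|f_{w_0}\|_\sigma\lesssim X^{\sigma-\beta},\qquad\|f_{w_0}^*\|_\sigma\lesssim X^{1-\sigma-\beta}.\tag{16}$$

### The auxiliary prime

Let $\mathfrak q\notin S$ have norm $q>2$. Put
$$f_{\mathfrak q}=\frac{\mathbf 1_{U_{\mathfrak q}}}{q-2}\sum_{\omega\ne1}\omega^{-1},$$
where $\omega$ runs over the nontrivial characters modulo $\mathfrak q$. Thus $f_{\mathfrak q}$ equals $1$ on $1+\mathfrak q$, and equals $-1/(q-2)$ on the other units.

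By (13), $f_{\mathfrak q}^*$ is supported on $\varpi^{-d}U_{\mathfrak q}$, and
$$f_{\mathfrak q}^*(\varpi^{-d}z)=\frac{\lambda q^{-d}}{q-2}\bigg((q-1)\sum_{u_1\cdots u_d\equiv z\ (\mathfrak q)}\psi_{\mathfrak q}\Big(\frac{u_1+\dots+u_d}\varpi\Big)-(-1)^d\bigg).$$
Deligne [De] bounds the inner sum by $d\,q^{(d-1)/2}$. Hence
$$|f_{\mathfrak q}^*|\ll q^{-(d+1)/2}\,\mathbf 1_{\varpi^{-d}U_{\mathfrak q}}.\tag{17}$$

## 7. Proof of Theorem 3

Put $f=\bigotimes_{w\in S}f_w$, $f^*=\bigotimes_{w\in S}f_w^*$ and $S'=S\cup\{\mathfrak q\}$.

**Lemma 10.** *We have*
$$\sum_{x\in K^\times}a\big((x)^{S'}\big)f(x)f_{\mathfrak q}(x)=\sum_{x\in K^\times}\overline{a\big((x)^{S'}\big)}\,f^*(x)f_{\mathfrak q}^*(x).\tag{18}$$

*Proof.* By (6), the left side equals
$$\int_{\operatorname{Re}\xi=2}L^{S'}(\xi,\rho)\prod_{w\in S'}\hat f_w(\xi_w)\,d\xi.$$
Only characters that are ramified at $\mathfrak q$ and unramified at $w_0$ occur. By Lemma 4 and (14), the integrand is entire on each line $\{\chi|\cdot|^s\}$. It also decays rapidly in vertical strips.

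Shift to $\operatorname{Re}\xi=-1$. The integral converges absolutely on both contours, by (2), (5) and Lemma 7. Apply (2) and (10), and replace $\xi$ by $|\cdot|\xi^{-1}$. The result is
$$\int_{\operatorname{Re}\xi=2}L^{S'}(\xi,\rho^\vee)\prod_{w\in S'}\widehat{f_w^*}(\xi_w)\,d\xi.$$
By (6) this is the right side of (18). The required integrability and locally uniform convergence follow from (11), (15), (17) and Proposition 8. ∎

### Choice of parameters

Let $A_1\ge1$ be a constant to be chosen. Apply Lemma 6 with $z=H^{A_1}$. This gives $Q$ with $H^{A_1}\le Q\le H^{AA_1}$, and a set $\mathcal Q$ of $\gg Q/\log Q$ primes with norm in $(Q,2Q]$. For $t_0$ large, (3) and (4) show that $z\ge|D_K|$ and that $\mathcal Q$ is disjoint from $S$. Put
$$G=e^{tn/5},\qquad Z=QH,\qquad X_0=Z^{(d+1)/2}/G.$$
Take $X=X_0$ if $w_0$ is archimedean. Otherwise let $X$ be the least power of $q_{w_0}$ that is at least $X_0$. Then $G\le H$ and $Q\le X_0\le X\lesssim X_0$.

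From here on the constant in $\lesssim$ may depend on $A_1$. The exponents in the factors $H^A$ come from Proposition 8 and (12), and do not depend on $A_1$.

The logarithms of $H$, $Q$ and $X$ are $O_{A_1}(tn\log t)$, and $\eta=1/t$. Hence
$$H^\eta,\quad Q^\eta,\quad X^\eta,\quad\log Q\quad\text{are all}\ \lesssim1.$$
Also $(2/3)^{|P|}\le G^{-1}$, by (3). Combining (3), (4), (12), (16) and Lemma 9, we obtain
$$\prod_{w\in S}\|f_w\|_{1+\eta}\lesssim\frac{X^{1-\beta}}H,\qquad\prod_{w\in S}\|f_w\|_{1-\alpha}\lesssim X^{1-\alpha-\beta},\tag{19}$$
$$\prod_{w\in S}\|f_w^*\|_{1+\eta}\lesssim\frac{H^{(d-1)/2}}{GX^\beta},\qquad\prod_{w\in S}\|f_w^*\|_{1-\alpha}\lesssim H^AX^{\alpha-\beta}.\tag{20}$$

We now average (18) over $\mathfrak q\in\mathcal Q$.

### The left side

The term $x=1$ equals $1$. Suppose that $x\ne1$ contributes. Then $x$ is integral outside $S$, and the support of $f$ gives $\prod_{w\in S}|x-1|_w\le A^nX$. By the product formula, $x\equiv1\pmod{\mathfrak q}$ for at most $\log(A^nX)/\log Q=O(1)$ primes $\mathfrak q\in\mathcal Q$.

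The average of $|f_{\mathfrak q}(x)|$ over $\mathcal Q$ is therefore $\ll(\log Q)/Q$. On the support of $f_{\mathfrak q}$ we have $(x)^{S'}=(x)^S$. By Proposition 8 and (19), the terms $x\ne1$ contribute on average
$$\lesssim\frac1Q\sum_xb\big((x)^S\big)|f(x)|\lesssim\frac{X^{1-\beta}}Z\big(1+H^AX^{-\alpha}\big).\tag{21}$$

### The right side

On the support of $f_{\mathfrak q}^*$ we have $(x)^{S'}=(x)^S\mathfrak q^d$. Apply (17), Proposition 8 with $\mathfrak a=\mathfrak q^d$, and (20). The absolute value of the right side of (18) is
$$\lesssim Q^{-(d+1)/2}\bigg(\frac{Q^dH^{(d-1)/2}}{GX^\beta}+H^AQ^{d(1-\alpha)}X^{\alpha-\beta}\bigg)\lesssim\frac{Z^{(d-1)/2}}{GX^\beta}\Big(1+H^A(X/Q^d)^\alpha\Big).\tag{22}$$

### Conclusion

We have $X\ge Q$. Since $d\ge3$, we also have $X/Q^d\lesssim H^d/Q$. As $Q\ge H^{A_1}$, we can fix $A_1$ so large that the last parentheses in (21) and (22) are both $\lesssim1$.

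By the choice of $X$, the two remaining bounds have the same size. So (18) gives
$$1\lesssim\frac{X_0^{1-\beta}}Z=Z^{\frac{d+1}2\left(\frac{d-1}{d+1}-\beta\right)}\,G^{-(1-\beta)}.$$
Take logarithms and use $1-\beta\ge4\alpha$:
$$\frac{d+1}2\Big(\frac{d-1}{d+1}-\beta\Big)\log Z\ \ge\ \frac{4\alpha}5\,tn-An\sqrt t\log t.$$
The constant $A$ here is independent of $t$, $n$, $C$ and $v_0$. For $t_0$ large, the right side is at least $\alpha tn/2$. Since $\log Z\ll tn\log t$, we conclude that
$$\frac{d-1}{d+1}-\beta\ \gg\ \frac1{\log t}\ \gg\ \frac1{\log\log C}.$$
This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎

## References

[A+] N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang, M. M. Wood, *Remarks on the disproof of the unit distance conjecture*, arXiv:2605.20695.

[AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120, 1989.

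[AH] E. Assing, P. Humphries, *Spectral fourth moments of Hecke–Maaß cusp forms*, arXiv:2607.13518.

[BB] V. Blomer, F. Brumley, *On the Ramanujan conjecture over number fields*, Ann. of Math. 174 (2011).

[BH] C. Bushnell, G. Henniart, *An upper bound on conductors for pairs*, J. Number Theory 65 (1997).

[BP] V. Blomer, A. Pascadi, *Bilinear forms with Kloosterman sums via quadratic characters*, arXiv:2607.24311.

[CST] J. Cogdell, F. Shahidi, T.-L. Tsai, *Local Langlands correspondence for $\mathrm{GL}_n$ and the exterior and symmetric square ε-factors*, Duke Math. J. 166 (2017).

[De] P. Deligne, *Applications de la formule des traces aux sommes trigonométriques*, in SGA 4½, Lecture Notes in Math. 569, 1977.

[DI] W. Duke, H. Iwaniec, *Estimates for coefficients of L-functions I*, in Automorphic Forms and Analytic Number Theory (Montréal, 1989).

[GL] S. Gelbart, E. Lapid, *Lower bounds for L-functions at the edge of the critical strip*, Amer. J. Math. 128 (2006).

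[He] G. Henniart, *Sur la fonctorialité, pour GL(4), donnée par le carré extérieur*, Mosc. Math. J. 9 (2009).

[HMR] F. Hajir, C. Maire, R. Ramakrishna, *Cutting towers of number fields*, Ann. Math. Québec 45 (2021).

[HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151, 2001.

[HZ] T. Huang, S. Zhao, *On Ramanujan primes for Hecke–Maass cusp forms*, arXiv:2605.09807.

[Ki1] H. Kim, *Langlands–Shahidi method and poles of automorphic L-functions: application to exterior square L-functions*, Canad. J. Math. 51 (1999).

[Ki2] H. Kim, *Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$*, with Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).

[Ko] H. Koch, *Galois theory of p-extensions*, Springer, 2002.

[KSh1] H. Kim, F. Shahidi, *Functorial products for $\mathrm{GL}_2\times\mathrm{GL}_3$ and the symmetric cube for $\mathrm{GL}_2$*, Ann. of Math. 155 (2002).

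[KSh2] H. Kim, F. Shahidi, *Cuspidality of symmetric powers with applications*, Duke Math. J. 112 (2002).

[LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66, Part 2 (1999).

[LZ] W. Luo, F. Zhou, *On the Hecke eigenvalues of Maass forms*, arXiv:1405.4937.

[MS] W. Müller, B. Speh, *Absolute convergence of the spectral side of the Arthur trace formula for $\mathrm{GL}_n$*, Geom. Funct. Anal. 14 (2004).

[MW1] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. École Norm. Sup. 22 (1989).

[MW2] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge University Press, 1995.

[Ra] D. Ramakrishnan, *On the coefficients of cusp forms*, Math. Res. Lett. 4 (1997).

[Sa] W. Sawin, *An explicit lower bound for the unit distance problem*, arXiv:2605.20579.

[Sh1] F. Shahidi, *On the Ramanujan conjecture and finiteness of poles for certain L-functions*, Ann. of Math. 127 (1988).

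[Sh2] F. Shahidi, *A proof of Langlands' conjecture on Plancherel measures; complementary series for p-adic groups*, Ann. of Math. 132 (1990).

[She] D. She, *Local Langlands correspondence for the twisted exterior and symmetric square ε-factors of $\mathrm{GL}_n$*, arXiv:1910.02525.

[St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
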